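\documentclass[11pt, a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}

\title[The dichotomy conjecture for free structures with functions]{The algebraic dichotomy conjecture for freely amalgamated structures with functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\CSP}{CSP}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\ta}{\mathbf{a}}
\newcommand{\tb}{\mathbf{b}}
\newcommand{\tx}{\mathbf{x}}
\newcommand{\tu}{\mathbf{u}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\begin{abstract}
We prove the Bodirsky--Pinsker dichotomy conjecture for a class of templates which allows relations of any arity, non-trivial algebraic closure, and definable equivalence relations on tuples. The ground structure can be any finitely bounded homogeneous many-sorted structure whose functions lower the sort and which satisfies a weak form of free amalgamation. The template can be any first-order reduct of it which keeps the functions; no assumption is made on its core.

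If the core has a pseudo-Siggers polymorphism, we reduce the CSP to a tractable CSP over a finite domain. The main tool is a transfer lemma, which permits such a reduction when cyclic operations are available only for one layer of a solution at a time.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

For a relational structure $\B$ with finite signature, $\CSP(\B)$ asks whether a given finite conjunction of atomic formulas is satisfiable in $\B$. If $\B$ is finite, this problem is in P or NP-complete by the theorem of Bulatov and Zhuk~\cite{Bul,Zhuk}. We extend this dichotomy, with the conjectured borderline, to a class of infinite structures. Standard notions are collected in Section~\ref{sect:notation}.

\subsection{The tractability conjecture}

The following conjecture is due to Bodirsky and Pinsker; see~\cite{BP}.

\begin{conjecture}\label{conj}
Let $\B$ be a reduct of a finitely bounded homogeneous structure. If the core of $\B$ does not pp-interpret all finite structures with parameters, then $\CSP(\B)$ is in P.
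\end{conjecture}

In the remaining case $\CSP(\B)$ is NP-complete. Barto and Pinsker~\cite{BP} showed that the hypothesis holds if and only if the core has polymorphisms satisfying the \emph{pseudo-Siggers identity}
\begin{equation}\label{eq:siggers}
u\,s(x,y,x,z,y,z)= v\,s(y,x,z,x,z,y).
\end{equation}
The problem is thus to turn~\eqref{eq:siggers} into an algorithm. The conjecture is known, among other cases, for the reducts of $(\mathbb Q;<)$~\cite{BoKa}, of the homogeneous graphs~\cite{Graphs,BMPP}, of unary structures~\cite{BM}, of the random tournament~\cite{MP}, and of certain homogeneous hypergraphs~\cite{MNP}, and for the templates of the logic MMSNP~\cite{BMM}. Barsukov, Feller, Hadek, and Perinti~\cite{BFHP} recently obtained a dichotomy for edge-coloring problems with forbidden cliques.

\subsection{Reduction to finite domains}

A solution to an instance can be described by the types of its short tuples, and there are only finitely many such types. Bodirsky and Mottet~\cite{BM} used this to reduce $\CSP(\B)$ to a finite domain CSP, which is tractable when a pseudo-Siggers polymorphism acts on types. Ramsey theory makes any polymorphism act on types, but it adds a linear order to them and can destroy the identity~\eqref{eq:siggers}; see~\cite{MP,MNP}.

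Functions and equivalence relations make this worse. A solution decides which function values coincide, so the instance no longer tells us on which set the relations live. Our operations on types can only be constructed after some of these decisions have been made, while the decisions have to anticipate the rest of the instance. We show that a single finite domain CSP can look ahead far enough.

\subsection{The result}

A finite signature with sorts $1,\dots,\ell$ is \emph{stratified} if every function symbol has at least one argument, and its value has a smaller sort than each of its arguments. Functions are total. Let $\M$ be a countable homogeneous structure in such a signature. Its \emph{age} is the class of finite structures which embed into it.

\begin{definition}
A \emph{patchwork} is a many-sorted set covered by structures from the age of $\M$, called \emph{patches}, such that
\begin{itemize}
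\item substructures of patches are patches, and any two patches intersect in a common substructure;
\item every finite set of pairwise adjacent points lies in a patch, where two points are \emph{adjacent} if some patch contains both.
\end{itemize}
We call $\M$ \emph{free} if every finite patchwork has a map to $\M$ which is an embedding on every patch.
\end{definition}

A reduct of $\M$ \emph{keeps the functions} if the sorts and the graphs of the functions of $\M$ are among its relations. As usual for many-sorted structures, each argument of a relation has a fixed sort.

\begin{theorem}\label{thm:main}
Let $\M$ be a free finitely bounded homogeneous structure in a stratified signature. Let $\B$ be a reduct of $\M$ with finite signature which keeps the functions, and let $\A$ be its core. Then one of the following holds.
\begin{itemize}
\item[(i)] $\A$ pp-interprets all finite structures with parameters, and $\CSP(\B)$ is NP-complete.
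\item[(ii)] $\A$ has a pseudo-Siggers polymorphism, and $\CSP(\B)$ reduces in polynomial time to the CSP of a finite structure with a cyclic polymorphism. In particular, $\CSP(\B)$ is in P.
\end{itemize}
\end{theorem}

Here are three sources of free structures.
\begin{itemize}
\item[(a)] All functions are unary, and the age is closed under free amalgams. The union of the patches is then in the age. Indeed, in a minimal substructure outside the age, the elements which are not function values are pairwise adjacent, so this substructure would lie in a patch. Examples are generic graphs and hypergraphs with nested or crossing equivalence relations, with further relations on the classes.
\item[(b)] The functions have arbitrary arities, and the age is axiomatized by finitely many sentences $\forall\tx\,\neg\varphi(\tx)$. Here $\varphi$ is a conjunction of literals in which any two variables, distinct or not, are arguments of a common positive conjunct other than an equality. Given a patchwork, add a new element for every missing function value, repeatedly, and add no relations. A tuple satisfying $\varphi$ in the result would lie in a patch. The same construction proves the amalgamation property.
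\item[(c)] Missing relations can be filled in arbitrarily, as in the random tournament.
\end{itemize}
Without functions, the theorem speaks about all reducts, and includes the dichotomies for the random graph, the Henson graphs, the random tournament, and the problems of~\cite{BFHP}. Our main concern is the case with functions. For instance, take in~(b) a single function $c$ from pairs of vertices to colors. The theorem then classifies problems in which ordered pairs are to be colored from an infinite palette, subject to any fixed set of Boolean conditions on which colors and vertices coincide.

We do not settle Conjecture~\ref{conj} in full. What remains is discussed in Section~\ref{sect:disc}.

\subsection{Outline and proof strategy}

The algorithm looks for a solution in which every short tuple receives, instead of a type, an element of a finite free algebra generated by types. Relaxations of this form come from the theory of promise CSPs~\cite{BBKO,DO}. We turn such a formal solution into a real one in a bounded number of stages. The transfer lemma in Section~\ref{sect:transfer} shows that each stage only needs an operation which is cyclic on the information it is about to fix.

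These operations are built from canonical functions in the sense of~\cite{BPT}, which we study in Section~\ref{sect:canonical}. There we use~\eqref{eq:siggers}, adapting a doubling and counting argument of Barto, Kompatscher, Ol\v{s}\'ak, Pham, and Pinsker~\cite{BKOPP}. The stages are carried out in Section~\ref{sect:main}. The idea of comparing two operations by switching between them one vertex at a time is related to the cut-homotopies of~\cite{BFHP}.

\section{Definitions and Notation}\label{sect:notation}

We fix $\M,\B,\A$ as in Theorem~\ref{thm:main}, and write $[n]=\{1,\dots,n\}$.

\subsection{Structures and types}
A structure is \emph{homogeneous} if isomorphisms between its finite substructures extend to automorphisms. It is \emph{finitely bounded} if, for some $k_0$, a finite structure is in its age as soon as all substructures generated by at most $k_0$ elements are. A \emph{reduct} is a relational structure on the same domain with first-order definable relations.

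We write $\gen{X}$ for the substructure generated by $X$. The \emph{type} of a tuple is the isomorphism type of the substructure it generates, with the entries named. If a linear order is included, we speak of the \emph{ordered type}.

Terms in a stratified signature have bounded depth. Hence atomic formulas contain boundedly many variables, and there are polynomially many terms and atomic formulas in $n$ given variables. So $\M$ has at most $2^{n^{O(1)}}$ types of $n$-tuples and is $\omega$-categorical. Naming the types of short tuples turns $\M$ into a finitely bounded homogeneous relational structure, as in Conjecture~\ref{conj}. The relations of $\B$ are unions of types, so they make sense in every member of the age of $\M$.

\subsection{Cores and polymorphisms}
A \emph{pp-formula} is an existentially quantified conjunction of atomic formulas. If every pp-formula true of one tuple of $\B$ is true of another, then an endomorphism of $\B$ maps the first to the second~\cite{BN}. The \emph{core} $\A$ is the $\omega$-categorical structure which is homomorphically equivalent to $\B$ and whose endomorphisms are elementary~\cite{Cores}. It follows that homomorphisms $\A\to\B$ preserve and reflect pp-formulas. A \emph{polymorphism} of $\A$ is a homomorphism $\A^n\to\A$. The following is the main theorem of~\cite{BP}, in the form for stabilizers obtained in its proof.

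\begin{theorem}[\cite{BP}]\label{thm:BP}
Suppose that $\A$ does not pp-interpret all finite structures with parameters. Then for every finite $P\subseteq A$ there are polymorphisms $s,u,v$ of $\A$ satisfying~\eqref{eq:siggers} such that $s(a,\dots,a)=u(a)=v(a)=a$ for all $a\in P$.
\end{theorem}

From now on we assume that $\A$ satisfies this hypothesis.

\subsection{Minors and cyclic operations}
For an $n$-ary $f$ and $\pi\colon[n]\to[k]$, the \emph{minor} $f^\pi$ is given by $f^\pi(x_1,\dots,x_k)=f(x_{\pi(1)},\dots,x_{\pi(n)})$. An operation of arity $p\geq 2$ is \emph{cyclic} if $f(\tx)=f(\sigma\tx)$ for the cyclic shift $\sigma$, and \emph{idempotent} if $f(x,\dots,x)=x$. Finite structures with a cyclic polymorphism have their CSP in P~\cite{Bul,Zhuk}.

Let $C_0,C_1$ be disjoint non-empty sets. An operation $f$ has \emph{dictator} $i$ on $(C_0,C_1)$ if, for all arguments from $C_0\cup C_1$, its value lies in the same one of the two sets as its $i$-th argument.

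\begin{theorem}[\cite{BJ,BK}]\label{thm:cyclic}
A clone of idempotent operations on a finite set $Y$ contains a cyclic operation of every prime arity $p>|Y|$, unless there is a pair $(C_0,C_1)$ on which each of its operations has a dictator.
\end{theorem}

\subsection{The system of an instance}\label{sect:system}
Consider an instance of $\CSP(\B)$. We may assume that each variable has a unique sort. Let $V$ be the set of all terms in its variables; it has polynomial size. A subset of $V$ is \emph{closed} if it is closed under applying function symbols. Fix $k_1\geq\max(3,k_0)$ which is at least twice the arity of every symbol of $\M$ and $\B$. Fix $m$, independently of the instance, such that any $k_1$ terms generate at most $m$ terms. A \emph{scope} is a closed set of at most $m$ terms.

A \emph{system} $R$ consists of a finite set $R_U$ for every scope $U$, and of compatible \emph{restriction} maps $R_U\to R_{U'}$ for $U'\subseteq U$. A \emph{solution} of $R$ is a choice of one element from each $R_U$ which is compatible with restriction. A map between systems, or an operation on a system, consists of one map or operation for each scope. It is \emph{natural} if it commutes with restriction.

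A \emph{local solution} on $U$ is a map $\tau$ from $U$ onto a linearly ordered member of the age of $\M$ which respects the sorts, the functions, and the constraints contained in $U$. The order is arbitrary, and we identify isomorphic local solutions. They form a system $T$. Fix a bound $N$ on all $|T_U|$ which is independent of the instance, and a prime $p>N$.

The instance is satisfiable if and only if $T$ has a solution. One direction is clear. For the other, a solution of $T$ defines an equivalence relation on $V$ and a structure on the quotient, since any $k_1$ terms lie in a scope. This structure embeds into $\M$ because $k_1\geq k_0$, and the embedding satisfies every constraint. In particular, $\CSP(\B)$ is in NP.

\section{The Transfer Lemma}\label{sect:transfer}

Consider the variety generated by all algebras with at most $b$ elements and with one $p$-ary cyclic operation $c$. Let $F_b(Y)$ be its free algebra over $Y$; it is finite if $Y$ is. Every map $Y\to Y'$ extends to a homomorphism $F_b(Y)\to F_b(Y')$, so every system $R$ yields a system $F_b(R)$.

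\begin{definition}
A system $R$ is \emph{$b$-solvable} if $F_b(R)$ has a solution.
\end{definition}

A system with a solution is $b$-solvable. If $R$ is $b$-solvable, then all $R_U$ are non-empty, and every system which receives a natural map from $R$ is $b$-solvable.

For fixed $b$, the $b$-solvability of $T$ is an instance of a fixed finite domain CSP. The domain is $F_b([N])$, and the relations are the graphs of the homomorphisms induced by maps between subsets of $[N]$. These relations are preserved by $c$. So it suffices to find $b$, independent of the instance, such that $T$ has a solution whenever it is $b$-solvable.

A \emph{feature} of a system $R$ is a scope $S$ together with a function on $R_S$. It can be evaluated on $R_U$ for all $U\supseteq S$ by restriction. It is \emph{fixed} if the function is constant. A $p$-ary natural operation $t$ is \emph{cyclic on} a feature if the value of the feature at $t(\tau_1,\dots,\tau_p)$ is a cyclic function of its values at $\tau_1,\dots,\tau_p$.

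\begin{lemma}[The transfer lemma]\label{lem:transfer}
Let $b^+=N\cdot|F_b([N])|$. Let $R$ be a $b^+$-solvable subsystem of $T$ with a natural operation $t$ which is cyclic on each member of some set of features. Then we can prescribe values for these features such that the members of $R$ taking the prescribed values form a $b$-solvable subsystem.
\end{lemma}

\begin{proof}
Partition each $R_U$ into \emph{blocks} according to the values of those given features whose scope is contained in $U$. Restriction maps blocks into blocks, and $t$ induces a cyclic operation on the blocks. Let $X_U$ be the disjoint union of the sets $F_b(C)$ over all blocks $C$ of $R_U$. Then $X$ is a system with $|X_U|\leq b^+$. A solution of $X$ selects blocks which form a subsystem as required. It remains to find one.

There is a map $F_b(Y)\times F_b(Y')\to F_b(Y\times Y')$ which sends a pair of terms $(w,w')$ to the result of substituting $w'\bigl((y,y'):y'\in Y'\bigr)$ for each generator $y$ in $w$. It commutes with all maps of the generating sets. By iterating this map and then applying $t$ to the generators, we obtain for blocks $C_1,\dots,C_p$ a map
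\[
t'\colon F_b(C_1)\times\dots\times F_b(C_p)\to F_b(C),
\]
where $C$ is the block containing $t(C_1,\dots,C_p)$. This defines a natural operation $t'$ on $X$. The block $C$ does not change when the arguments are shifted. Hence
\[
t^*(\tu):=c\bigl(t'(\tu),t'(\sigma\tu),\dots,t'(\sigma^{p-1}\tu)\bigr)
\]
can be evaluated in $F_b(C)$. The operation $t^*$ is natural and cyclic.

Since $|X_U|\leq b^+$, the map $R_U\to X_U$ sending each element to the corresponding generator extends uniquely to a homomorphism $F_{b^+}(R_U)\to(X_U;t^*)$. By uniqueness these homomorphisms commute with restriction. They therefore send a solution of $F_{b^+}(R)$ to a solution of $X$.
\end{proof}

\section{Canonical Functions}\label{sect:canonical}

We regard a patchwork as a structure whose relations and partial functions are those of its patches, together with adjacency. Substructures are subsets closed under the partial functions. In a free amalgam of two patchworks over a common substructure, each set of pairwise adjacent points lies on one side. So the finite patchworks form a free amalgamation class. By Evans, Hubi\v{c}ka, and Ne\v{s}et\v{r}il~\cite[Theorem~1.3]{EHN}, the class of all linear orderings of the members of a free amalgamation class, with relations and partial functions, is a Ramsey class. Let $\G$ be the Fra\"iss\'e limit of the ordered finite patchworks. It has finitely many types of each length; types in $\G$ always include the order.

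An $n$-ary function from a patchwork to $\B$, defined on tuples whose entries have equal sort, is \emph{admissible} if it preserves the relations of $\B$ in the following sense: whenever each of $n$ tuples lies in some patch and satisfies a given relation there, their componentwise image satisfies it as well. Admissible functions to $\A$ are defined in the same way.

An admissible function $f$ from $\G$ to $\B$, given together with a linear order on $M$, is \emph{canonical} if the ordered type of $(f(\ta_1),\dots,f(\ta_k))$ depends only on the type of the concatenation of $\ta_1,\dots,\ta_k$, for all $k$. The resulting map on types is the \emph{behavior} of $f$. Minors of canonical functions are canonical.

\begin{lemma}\label{lem:canon}
Suppose that for every finite substructure $Q$ of $\G$ we are given admissible functions $f^Q_1,\dots,f^Q_k$ from $Q$ to $\B$, of arities independent of $Q$, each with a linear order on $M$. Then there are canonical $f_1,\dots,f_k$ with the following property. For every finite $Q_0\subseteq\G$ there is an embedding $\varepsilon$ of $\gen{Q_0}$ into some $Q$ such that, for each $j$, the tuples of all values of $f_j$ and of $f^Q_j\circ\varepsilon$ on $Q_0$ have the same ordered type.
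\end{lemma}

\begin{proof}
Ordered types are determined by subtuples of bounded length. Color the tuples of $Q$ of the corresponding lengths by the ordered types of their images. The number of colors is independent of $Q$. By the Ramsey property, a large enough $Q$ contains a copy of $\gen{Q_0}$ on which the colors depend only on the types. Let $Q_0$ exhaust $\G$, and apply K\H{o}nig's lemma and the homogeneity of $\M$.
\end{proof}

The next proposition is the only place where we use Theorem~\ref{thm:BP} and the freeness of $\M$.

\begin{proposition}\label{prop:nodictator}
Let $\xi$ assign to every $n$-ary canonical function, for all $n$, an element of $[n]$ which depends only on its behavior. Then $\xi(f^\pi)\neq\pi(\xi(f))$ for some $n$-ary canonical $f$ and some $\pi\colon[n]\to[2]$.
\end{proposition}

\begin{proof}
Suppose not. Composing with all maps $[k]\to[2]$, we see that $\xi(f^\pi)=\pi(\xi(f))$ for all $\pi\colon[n]\to[k]$.\medskip

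\noindent\textit{Step 1}: We claim that for every $q\geq0$ there are canonical functions $t_1,\dots,t_{2^q}$ of a common arity $n$, with pairwise distinct values $\xi(t_j)$, such that
\begin{itemize}
\item[$(*)$] for every finite substructure $Q$ of $\G$ there are an admissible $t$ from $Q$ to $\A$ and homomorphisms $w_j\colon\A\to\B$ with $t_j=w_jt$ on $Q$ for all $j$.
\end{itemize}
Factorizations as in $(*)$ are inherited in Lemma~\ref{lem:canon}, since automorphisms of $\M$ can be absorbed into the $w_j$. For $q=0$, map $Q$ to $\M$ by freeness, compose with homomorphisms $\B\to\A\to\B$, and apply that lemma.

For the induction step, take $Q,t,w_j$ as in $(*)$. Apply Theorem~\ref{thm:BP} to the image of $t$, and set $t'=s(t(\tx_1),\dots,t(\tx_6))$ for six disjoint lists of variables. Consider $w_jut'$ and $w_jvt'$, both with the order belonging to $t_j$. Identifying the six lists turns each of them into $t_j$. Identifying the lists according to the two sides of~\eqref{eq:siggers} turns them into the same function. Lemma~\ref{lem:canon} yields canonical functions $t_{j,u}$ and $t_{j,v}$ which satisfy $(*)$ and whose behaviors satisfy these identities. By the first identity, $\xi(t_{j,u})$ and $\xi(t_{j,v})$ both occupy position $\xi(t_j)$ in their list. By the second, the two lists are different, since the two sides of~\eqref{eq:siggers} differ in every position. This proves the claim.\medskip

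\noindent\textit{Step 2}: Atomic formulas have boundedly many variables, say at most $d$. Let $Q_*$ be a finite substructure of $\G$ realizing every type of length $2d$. For each non-empty $Y\subseteq[2]^q$ choose a map $\pi=(\pi_1,\dots,\pi_q)\colon[n]\to Y$ which maps the set of all $\xi(t_j)$ onto $Y$. Associate with $Y$ the type in $\M$ of the tuple of all values of $t_1^{\pi_1},\dots,t_1^{\pi_q}$ on $Q_*$. This tuple has length $O(q)$, so there are $2^{q^{O(1)}}$ possible types. For large $q$, two distinct sets $Y,Y'$, with maps $\pi,\pi'$, receive the same type. Say $y\in Y\setminus Y'$, and choose $j$ with $\pi(\xi(t_j))=y$.

Let $Q$ be any finite substructure of $\G$. By canonicity and the choice of $Q_*$, the value tuples of $(t_1^{\pi'_i})_{i\leq q}$ and $(t_1^{\pi_i})_{i\leq q}$ on $Q$ have the same type. By $(*)$, the latter satisfies the same pp-formulas as the value tuple of $(t_j^{\pi_i})_{i\leq q}$. So there is an endomorphism $w$ of $\B$ with $(wt_1)^{\pi'_i}=t_j^{\pi_i}$ on $Q$ for all $i$. Apply Lemma~\ref{lem:canon} to the functions $wt_1$, with the order belonging to $t_j$. We obtain a canonical $g$ such that $g^{\pi'_i}$ and $t_j^{\pi_i}$ have the same behavior for all $i$. Then $y=\pi(\xi(t_j))=\pi'(\xi(g))\in Y'$, a contradiction.
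\end{proof}

We also need to know when two values of a canonical function coincide. Let $\ta$ be an $n$-tuple of points of $\G$ of equal sort in which no two distinct entries are adjacent. Let $L$ be the set of points of smaller sort in $\gen{\ta}$. A \emph{variant} of $\ta$ is an image of $\ta$ under an automorphism of $\G$ fixing $L$ pointwise.

\begin{lemma}\label{lem:essential}
For every $n$-ary canonical $f$ there is a set $I\subseteq[n]$ of \emph{essential positions}, depending only on the type of $\ta$, with the following properties.
\begin{itemize}
\item[(1)] If $f(\ta)=f(\tb)$ and $j\in I$, then $a_j$ is an entry of $\tb$.
\item[(2)] If a variant $\ta'$ agrees with $\ta$ on $I$, then $f(\ta')=f(\ta)$.
\end{itemize}
\end{lemma}

\begin{proof}
A \emph{substitute} for an entry $a$ is a point which yields a variant when it replaces all occurrences of $a$. Call $a$ inessential if no substitute changes the value of $f$, and let $I$ be the set of positions of the other entries.

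For (1), let $f(\ta)=f(\tb)$, and let $a$ be an entry of $\ta$ but not of $\tb$. Put $P=\gen{\ta,\tb}$. Since functions lower the sort, $P\setminus\{a\}$ is a substructure. Amalgamating two copies of $P$ freely over it, we find a substitute $a'$, not adjacent to $a$, with which the value of $f$ is still $f(\tb)$. Any two pairs of non-adjacent substitutes have the same type over $\gen{\ta}\setminus\{a\}$, up to exchanging the members of a pair. So non-adjacent substitutes always give the same value. By free amalgamation, for any two substitutes there is a third adjacent to neither. Hence $a$ is inessential.

For (2), free amalgamation provides a third variant with the same essential entries whose inessential entries are adjacent to no entry of $\ta$ or $\ta'$. So we may assume that the inessential entries of $\ta'$ are adjacent to no entry of $\ta$. Replace the entries of $\ta$ one by one by $\max(a_j,a'_j)$, starting with the largest. Each step preserves the order of the entries, and is therefore a substitution for an inessential entry or changes nothing. The same tuple is reached in the same way from $\ta'$.
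\end{proof}

\section{Proof of the main result}\label{sect:main}

Write $V_{<\lambda}$ and $V_{\leq\lambda}$ for the closed sets of terms of sort less than $\lambda$ and at most $\lambda$. We regard a scope $S$ as a feature by means of the identity function, so $S$ is fixed in a $b$-solvable system $R$ if $|R_S|=1$. We treat the sorts in increasing order. Given a subsystem $R$ of $T$ in which all scopes in $V_{<\lambda}$ are fixed, we fix further features in the following stages.
\begin{itemize}
\item[A:] the scopes $\gen{x}$, for $x$ of sort $\lambda$;
\item[B:] the truth values of $x=y$ on $\gen{x,y}$, for $x,y$ of sort $\lambda$;
\item[C$_r$:] for $r=1,\dots,m$, the scopes in $V_{\leq\lambda}$ whose terms take exactly $r$ distinct values.
\end{itemize}
Throughout, $R$ is $b$-solvable for some $b$, and in each stage we need an operation as in Lemma~\ref{lem:transfer}.

Put $W=V_{<\lambda}$ in Stages A and B, and $W=V_{\leq\lambda}$ in the Stages C$_r$. All equalities between terms in $W$ are fixed in $R$. They define an equivalence relation $\sim$ on $W$ compatible with the functions; by a \emph{class} we mean a class of $\sim$. A local solution on $U$ is \emph{exact} if its kernel on $U\cap W$ is given by $\sim$. Its \emph{skeleton} is its restriction to $U\cap V_{<\lambda}$; in the Stages C$_r$, the skeleton also records its values on the features of Stages A and B. Thus all members of $R_U$ are exact and have the same skeleton.

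\subsection{Basic operations}

Let $Z\subseteq W$ be a closed union of classes. A \emph{marking} selects a substructure of the image of every exact local solution $\tau$, on every scope $U$, by one of the following rules.
\begin{itemize}
\item[(M1)] For a given closed union of classes $X$ with $Z\subseteq X\subseteq W$, select $\tau(U\cap X)$.
\item[(M2)] In Stages A and B only: for a given set of ordered types of single elements, select all elements of sort less than $\lambda$, and those of sort $\lambda$ whose ordered type is in this set.
\end{itemize}
A $k$-ary \emph{basic operation} $g$ is specified by $Z$, an $n$-ary canonical function $f$, a map $\pi\colon[n]\to[k]$, and a marking for each of its $k$ arguments. It applies to exact local solutions $\tau_1,\dots,\tau_k$ on $U$ which agree on $U\cap Z$, as follows.

Let $D_0$ be their common image of $U\cap Z$, and let $D_i\supseteq D_0$ be the marked substructure of $\tau_i$. Amalgamate $D_1,\dots,D_k$ freely over $D_0$, as patchworks. Then attach, for every $j\in[n]$, a copy of the image of $\tau_{\pi(j)}$ freely over $D_{\pi(j)}$. Order the result by listing first $D_0$, then $D_1\setminus D_0,\dots,D_k\setminus D_0$, and then the remaining parts of the $n$ copies, each part in its own order. Embed it into $\G$. Every $x\in U$ now has a value in each of the $n$ copies, and these form a tuple $\ta_x$. Define $g(\tau_1,\dots,\tau_k)$ to be the map $x\mapsto f(\ta_x)$, ordered by the order belonging to $f$.

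This is a local solution, because $f$ is admissible and $\B$ keeps the functions. It does not depend on the embedding, because $f$ is canonical. For $U'\subseteq U$, the entries of the tuples $\ta_x$ with $x\in U'$ form a substructure, and it is the one obtained from the restrictions to $U'$. Hence $g$ commutes with restriction. Distinct entries of $\ta_x$ are not adjacent, so Lemma~\ref{lem:essential} applies. Its first item gives:
\begin{equation}\label{eq:ess}
\text{if $f(\ta_x)=f(\ta_y)$ and $j$ is essential for $\ta_x$, then $\tau_{\pi(j)}(x)=\tau_{\pi(j)}(y)$.}
\end{equation}

\begin{lemma}\label{lem:skeleton}
The skeleton of $g(\tau_1,\dots,\tau_k)$ depends only on the skeletons of $\tau_1,\dots,\tau_k$.
\end{lemma}

\begin{proof}
Since $g$ commutes with restriction, only the equalities between terms $x,y$ of sort $\lambda$ in the Stages C$_r$ need an argument. If $x\sim y$, then $\ta_x=\ta_y$. Suppose that $x\not\sim y$ and $f(\ta_x)=f(\ta_y)$. By~\eqref{eq:ess}, neither tuple has an essential position. Other arguments with the same skeletons can be embedded into $\G$ so that the part belonging to $U\cap V_{<\lambda}$ is the same as before. The new tuples for $x$ and $y$ are then variants of $\ta_x$ and $\ta_y$, and have the same values by Lemma~\ref{lem:essential}(2).
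\end{proof}

\subsection{Normalization}

We now make the basic operations idempotent. This is done twice for each sort: before Stage A, for use in A and B, and before Stage C$_1$, for use in all C$_r$.

The \emph{diagonal} of a basic operation $g$ is the map $\delta_g(\tau)=g(\tau,\dots,\tau)$, which is defined on all exact local solutions. Call an exact local solution \emph{stable} if it remains exact under every finite sequence of diagonals. By Lemma~\ref{lem:skeleton}, stability depends only on the skeleton.

If $R$ has an unstable member, apply to $R$ a shortest sequence of diagonals which makes some member inexact. The image is a $b$-solvable subsystem. By Lemma~\ref{lem:skeleton} it still has a single skeleton on each scope, so all features fixed so far remain fixed. Its relation $\sim$ is strictly coarser. Repeating this with the new $\sim$, we may assume that all members of $R$ are stable.

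The stable local solutions form a subsystem, on which the diagonals generate a finite monoid of natural maps. Choose an idempotent $e$ of this monoid whose image $K$ has minimal total size, and fix an expression for $e$ as a product of diagonals. By minimality, every $e\delta_g$ permutes every $K_U$. So $(e\delta_g)^{N!}$ is the identity on $K$. Replace $R$ by $e(R)$, and then enlarge it to the system of all members of $K$ which take the same values on the features fixed so far. Lemma~\ref{lem:transfer} preserves this form of $R$.

Suppose that all scopes contained in $Z$ are fixed in $R$, so that $g$ applies to members of $R$. Put
\[
\hat g:=(e\delta_g)^{N!-1}\,e\,g.
\]
For arguments from $R_U$, the value of $g$ has the same skeleton as $\delta_g(\tau_1)$, and so it is stable. Hence $\hat g(\tau_1,\dots,\tau_k)$ is defined, and it is the unique $\rho\in K_U$ with
\begin{equation}\label{eq:hat}
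e\delta_g(\rho)=e\,g(\tau_1,\dots,\tau_k).
\end{equation}
It follows that $\hat g$ is idempotent and commutes with restriction. Thus it preserves the values on fixed scopes, and is a natural operation on $R$. Note that its component at $U$ depends only on the component of $g$ at $U$, and that normalization commutes with minors.

\begin{lemma}\label{lem:switch}
Let $Z$ be as above, and let $S$ be a scope. Let $\mu_0,\mu_1$ be markings which on $S$ always select the image of $S\cap Z$ and the whole image, respectively. Suppose that for every basic operation $g$ with this $Z$, the operation $\hat g$ has a dictator on some given pair $(C_0,C_1)$ in $R_S$.

Then there are binary basic operations $g,g'$ such that $\hat g$ and $\hat g'$ have different dictators, and such that $g$ and $g'$ differ only in the marking of one argument, which is $\mu_0$ for one of them and $\mu_1$ for the other.
\end{lemma}

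\begin{proof}
For a canonical $f$, let $g_f$ be the basic operation in which $\pi$ is the identity and all markings are given by (M1) with $X=Z$. Let $\xi(f)$ be the dictator of $\hat g_f$. Take $f$ and $\pi\colon[n]\to[2]$ from Proposition~\ref{prop:nodictator}, and consider the binary basic operations with these $f,\pi$ and the markings
\[
(\mu_0,\mu_0),\qquad(\mu_1,\mu_0),\qquad(\mu_1,\mu_1).
\]
On $S$, the first equals $(g_f)^\pi$, because its $n$ copies meet only in $D_0$. The third equals $g_{f^\pi}$, because copies of the same argument coincide. After normalization they have the distinct dictators $\pi(\xi(f))$ and $\xi(f^\pi)$. So two consecutive operations in the list are as required.
\end{proof}

The proofs below are symmetric in the two arguments. We therefore always assume that $g$ and $g'$ differ in the marking of the first argument, that $\hat g$ has dictator $1$, and that $\hat g'$ has dictator $2$.

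\subsection{The stages}

Let $\mathcal C$ be the clone of all idempotent natural operations on $R$. If $t\in\mathcal C$ is cyclic on some scopes and $t'\in\mathcal C$ is cyclic on another, then $t'(t(\tx),t(\sigma\tx),\dots,t(\sigma^{p-1}\tx))$ is cyclic on all of them. So in Stages A and C$_r$ we may consider one scope $S$ at a time. By Theorem~\ref{thm:cyclic}, it suffices to refute that all of $\mathcal C$ has dictators on a pair $(C_0,C_1)$ in $R_S$.

\begin{lemma}\label{lem:A}
In Stage A, some natural operation on $R$ is cyclic on all features of the stage.
\end{lemma}

\begin{proof}
Suppose that $(C_0,C_1)$ is such a pair for $S=\gen{x}$. Let $Z$ be the union of the classes meeting $S\setminus\{x\}$. Let $\mu_0,\mu_1$ be the markings (M2) which select no element and every element of sort $\lambda$, respectively, and take $g,g'$ from Lemma~\ref{lem:switch}.

Members of $R_S$ are ordered types of single elements. So there is a basic operation $g''$ which in the first argument marks the elements of sort $\lambda$ with ordered type in $C_0$ as $g$ does, and the others as $g'$ does. On $S$ it agrees with $g$ if the first argument is in $C_0$, and with $g'$ otherwise.

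Let $\tau_0\in C_0$ and $\tau_1\in C_1$. Since $\rho:=\hat g(\tau_0,\tau_1)$ lies in $C_0$, we have
\[
e\delta_{g''}(\rho)=e\delta_g(\rho)=e\,g(\tau_0,\tau_1)=e\,g''(\tau_0,\tau_1).
\]
By~\eqref{eq:hat}, $\hat g''(\tau_0,\tau_1)=\rho$, so $\hat g''$ has dictator $1$. Hence $\rho':=\hat g''(\tau_1,\tau_0)$ lies in $C_1$, and
\[
e\delta_{g'}(\rho')=e\delta_{g''}(\rho')=e\,g''(\tau_1,\tau_0)=e\,g'(\tau_1,\tau_0).
\]
Thus $\hat g'(\tau_1,\tau_0)=\rho'\in C_1$, although $\hat g'$ has dictator $2$.
\end{proof}

\begin{lemma}\label{lem:B}
In Stage B, some natural operation on $R$ is cyclic on all features of the stage.
\end{lemma}

\begin{proof}
Call terms $x,y$ of sort $\lambda$ \emph{alike} in a local solution if their values have the same ordered type, and $w(x)$ and $w(y)$ have the same value for every term $w$ in one variable other than the variable itself. In $R$ this does not depend on the local solution, and it partitions the terms of sort $\lambda$ into \emph{families}. Terms in different families are never identified in $R$. A family is \emph{open} if it contains $x,y$ for which $x=y$ is not fixed.

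Say that an operation on $R$ \emph{reads} the set $J$ of arguments at a family if its value identifies two members of the family precisely when all arguments in $J$ do. Call a natural operation \emph{regular} if it reads a non-empty set at every open family. We shall find for each open family $\Phi$ a regular binary $\iota_\Phi$ which reads $\{1,2\}$ at $\Phi$. This suffices. Indeed, for a regular binary $\iota$, the operation $\iota_\Phi(\iota(\tau,\tau'),\iota(\tau',\tau))$ is regular, and reads $\{1,2\}$ at $\Phi$ and wherever $\iota$ does. So a single $\iota$ reads $\{1,2\}$ at all open families, and $\iota(\tau_1,\iota(\tau_2,\dots,\iota(\tau_{p-1},\tau_p)\dots))$ is as required.\medskip

\noindent\textit{Step 1}: Every $\hat g$ is regular. If $x,y$ are alike in all arguments of a basic operation, then $\ta_y$ is a variant of $\ta_x$, and $x,y$ are alike in the value. By Lemma~\ref{lem:essential}(2) and~\eqref{eq:ess}, the value identifies them if and only if the arguments in $\pi(I)$ do, where $I$ is the set of essential positions.

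Now compute $\hat g(\tau_1,\dots,\tau_k)$ by applying $g$ and then one diagonal after another. On $\gen{x}$, this computation is the same as that of $(e\delta_g)^{N!}(\tau)=\tau$ for any $\tau$ in $R$. In an open family, some such $\tau$ separates two terms. Therefore
\begin{itemize}
\item[$(\dagger)$] in every step of the computation of $\hat g$, every member $x$ of an open family has an essential position in $\ta_x$.
\end{itemize}
So the diagonals do not change the equalities within an open family, and $\hat g$ reads the non-empty set $\pi(I)$ obtained in the first step.\medskip

\noindent\textit{Step 2}: Fix an open family $\Phi$. If some $\hat g$ reads at least two arguments at $\Phi$, a binary minor of it serves as $\iota_\Phi$. Otherwise, choose $x_0,y_0\in\Phi$ for which $x_0=y_0$ is not fixed. Let $S=\gen{x_0,y_0}$, and partition $R_S$ into $C_0,C_1$ according to this equality. Then every $\hat g$ has a dictator on $(C_0,C_1)$. Apply Lemma~\ref{lem:switch}, with $Z$ the union of the classes meeting $S\setminus\{x_0,y_0\}$ and with $\mu_0,\mu_1$ as in Lemma~\ref{lem:A}. We obtain $g,g'$ such that, at $\Phi$, the operation $\hat g$ reads $\{1\}$ and $\hat g'$ reads $\{2\}$.

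Let $\tau,\tau'\in R_U$, and let $X\subseteq\Phi\cap U$ be \emph{saturated} in $\tau$, meaning that $\tau$ identifies no term in $X$ with a term outside $X$. Define $g^X$ like $g$, except that in the first argument the values of the terms in $X$ are marked as in $g'$. Define $\hat g^X$ from $g^X$ and its diagonal by the same formula as before. We check that this makes sense. On $U\cap V_{<\lambda}$ the computation is that of $\hat g$, so all intermediate results are stable. On $\gen{x}$ it is that of $\hat g'$ if $x\in X$, and that of $\hat g$ otherwise.

Suppose that $g^X(\tau,\tau')$ identifies $x\in X$ with some $y\notin X$. By~\eqref{eq:ess} applied to $x$, we get $\tau'(x)=\tau'(y)$, so $y\in\Phi$. By~\eqref{eq:ess} applied to $y$, we then get $\tau(x)=\tau(y)$, a contradiction. By $(\dagger)$ and~\eqref{eq:ess}, the subsequent diagonals identify no member of $\Phi$ with a new term. Hence $X$ stays saturated, and $\hat g^X(\tau,\tau')$ is a well-defined member of $R_U$. It has the equalities of $\tau'$ within $X$, those of $\tau$ within $\Phi\setminus X$, and none between these two sets. On pairs from other families it agrees with $\hat g$.\medskip

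\noindent\textit{Step 3}: Let $h$ be a large number. Given $\tau,\tau'\in R_U$, label the elements of the image of $\tau$ by numbers from $[h]$ in a strictly increasing way. Let $X_j$ be the set of terms in $\Phi\cap U$ whose value has label $j$. Set
\[
\rho_0=\tau,\qquad\rho_j=\hat g^{X_j}(\rho_{j-1},\tau')\quad(j=1,\dots,h).
\]
By induction, $\rho_j$ identifies $x,y\in\Phi\cap U$ if and only if $\tau(x)=\tau(y)$ and, in case this value has label at most $j$, also $\tau'(x)=\tau'(y)$. In particular $X_{j+1}$ is saturated in $\rho_j$, as needed. So $\rho_h$ identifies two members of $\Phi$ if and only if both $\tau$ and $\tau'$ do.

This construction commutes with restriction when labels are inherited. The numbers of triples $(U,\tau,\tau')$ and of possible results are finite and independent of $h$. By Ramsey's theorem, for large $h$ there is an $m$-element subset of $[h]$ such that, for each triple, all increasing labelings from this subset give the same $\rho_h$. Let $\iota_\Phi(\tau,\tau')$ be this result. Then $\iota_\Phi$ is natural and reads $\{1,2\}$ at $\Phi$. At the other families it acts as an iterate of $\hat g$, so it is regular.
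\end{proof}

\begin{lemma}\label{lem:C}
In Stage C$_r$, some natural operation on $R$ is cyclic on all features of the stage.
\end{lemma}

\begin{proof}
Let $S\subseteq V_{\leq\lambda}$ be a scope meeting exactly $r$ classes, and suppose that all of $\mathcal C$ has dictators on a pair $(C_0,C_1)$ in $R_S$. Call a class $\alpha$ meeting $S$ a \emph{generator} if $S\setminus\alpha$ is closed. Every other class meeting $S$ contains a function value of terms in $S$ of larger sort. Hence a member of $R_S$ is determined by the ordered type of the tuple of its values on the generators.

Let $\alpha$ be a generator, of sort $\nu$, and let $Z$ be the union of the other classes meeting $S$. Then $Z$ is closed, and all scopes contained in it have been fixed in earlier stages. The sets $Z\cup V_{<\nu}$ and $Z\cup V_{<\nu}\cup\alpha$ are closed as well, since functions lower the sort. Apply Lemma~\ref{lem:switch} to the markings (M1) given by these two sets. We obtain $g_\alpha,g'_\alpha\in\mathcal C$ with dictators $1$ and $2$ which agree on all scopes disjoint from $\alpha$.

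If $h,h'\in\mathcal C$ are binary with dictators $1$ and $2$, then so are $g_\alpha(h,h')$ and $g'_\alpha(h,h')$. These two agree on all scopes disjoint from $\alpha$. By idempotence they also agree on all scopes where $h$ and $h'$ agree. Starting with the two projections and going through the generators, we find $h,h'\in\mathcal C$ with dictators $1$ and $2$ which agree on every scope that misses some generator.

Define $h^*$ on $R_U$ as follows. Let $h^*(\tau,\tau')=h(\tau,\tau')$ if $U$ meets all generators and the values of $\tau$ on them have the same ordered type as in some member of $C_0$. Otherwise let $h^*(\tau,\tau')=h'(\tau,\tau')$. On a smaller scope, either the same case applies or $h$ and $h'$ agree. Hence $h^*\in\mathcal C$. But on $S$ it maps both $C_0\times C_1$ and $C_1\times C_0$ into $C_0$, so it has no dictator.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
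We have seen that $\CSP(\B)$ is in NP. If $\A$ pp-interprets all finite structures with parameters, then it is NP-hard; see~\cite{BP}. Otherwise Theorem~\ref{thm:BP} applies, as we have been assuming.

There are $L=\ell(m+2)$ stages in total. Put $b_0=1$ and $b_{i+1}=b_i^+$; these numbers do not depend on the instance. Suppose that $T$ is $b_L$-solvable, and go through the stages starting from $R=T$. Normalization preserves $b$-solvability for every $b$. In each stage, Lemma~\ref{lem:A}, \ref{lem:B}, or~\ref{lem:C} supplies the operation needed in Lemma~\ref{lem:transfer}, which fixes the features of the stage and lowers the index of $b_i$ by one. In the end we have a subsystem of $T$ with exactly one element on each scope. This is a solution of $T$.

So the instance is satisfiable if and only if $T$ is $b_L$-solvable. By Section~\ref{sect:transfer}, the latter is an instance, computable in polynomial time, of the CSP of a fixed finite structure with a cyclic polymorphism.
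\end{proof}

\section{Discussion}\label{sect:disc}

The algorithm never computes a core or a polymorphism. Its finite template depends only on $\M$ and on the arities of $\B$, and all operations of Section~\ref{sect:main} occur only in the proof of its correctness. We have made no attempt to keep this template small.

Two restrictions of Theorem~\ref{thm:main} are used in an essential way. The first is that $\B$ keeps the functions. This makes the action of a polymorphism on one sort independent of the larger sorts, and so provides the order of the stages. For a structure which is merely interpretable in the random graph, the elements on which a value depends can vary with its type, and we do not know how to order the stages. The transfer lemma itself makes no such assumption.

The second is freeness. It allows us to pull apart two copies of a local solution at one class while leaving all other classes in place. This is impossible in $(\mathbb Q;<)$ as long as the instance leaves the order undecided. The tractable temporal CSPs of~\cite{BoKa} suggest that an extension to ordered structures will need a number of stages which grows with the instance.

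\end{document}
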